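\documentclass[10pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Undecidability of translational tiling of the plane with 2 tiles]
{Undecidability of translational tiling of \\ the plane with 2 tiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 52C22, 68Q17}
\keywords{tiling, translation, polyomino, undecidability}

\begin{abstract}
We prove that no algorithm decides whether two given finite subsets of $\Z^2$ tile $\Z^2$ by translation.
Neither the dimension nor the number of tiles can be lowered.
One of the two tiles can be fixed to be the four-cell set $\{0,1,63,64\}\times\{0\}$.
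Alternatively, one tile can be required to be a connected polyomino and the other a pair of dominoes,
or both tiles can be required to be connected through edges and corners.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Tiling and undecidability}

Berger proved in 1966 that there is no algorithm for deciding whether a set of Wang tiles can tile the plane~\cite{Ber},
and Golomb transferred this result to polyominoes~\cite{Gol}.
Both results use arbitrarily many tiles.
Ollinger showed that $11$ polyominoes are enough when only translations are allowed~\cite{Oll}.
This raised the question of finding all pairs $(n,\,k)$ for which tiling $\Z^n$ by translates of $k$ given tiles is undecidable.

The problem is decidable for $n=1$ (see~\cite{GT2}), and for $(n,\,k)=(2,\,1)$ by a theorem of Bhattacharya~\cite{Bha}.
Greenfeld and Tao proved undecidability for two tiles~\cite{GT2} and later for one tile~\cite{GT1},
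in versions where the dimension is part of the input and a periodic subset is to be tiled.
In a fixed dimension, Kim proved undecidability for $(3,\,2)$~\cite{Kim}.
Demaine and Langerman have since reached $(3,\,1)$~\cite{DL}, building on~\cite{GT1, Kim} and on an aperiodic tile of OpenAI~\cite{OAI}.
In the plane, Stade proved undecidability for four connected tiles~\cite{Sta},
and Yang and Zhang for four disconnected tiles~\cite{YZ4}.
The smallest number so far is three, obtained by the MIT--ULB CompGeom Group with disconnected tiles allowed~\cite{MIT}.
Thus, for tiles that need not be connected, the only open pair is $(2,\,2)$; see~\cite[Table~1]{DL}.

We prove that the problem is undecidable for $(n,\,k)=(2,\,2)$. It stays undecidable under any one of the following restrictions.
\begin{itemize}
\item One tile is the fixed set $\{0,\,1,\,63,\,64\}\times\{0\}$ (Theorem~\ref{thm:fixed}).
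\item Both tiles are corner-connected, meaning that their cells are joined through edges or corners (Corollary~\ref{cor:corner}).
\item One tile is connected through edges, and the other consists of two dominoes (Theorem~\ref{thm:connected}).
\end{itemize}
We do not settle the case in which both tiles are connected through edges.

As in~\cite{Kim}, a large tile called the brick stores a state in its position, and a small tile called the filler takes up the remaining space.
Sliding blocks also carry the states in~\cite{Sta}, and integers with distinct differences (Golomb rulers) are used in~\cite{YZ3}.
The new point is the role of the filler. It leaves a run of odd length at regular intervals in every row.
These runs force the bricks to appear, and they confine each brick to a short range of positions.

Section~2 gives a planar version of Kim's method for making tiles connected.
Section~3 introduces the difference problem and shows that it is undecidable.
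Section~4 encodes this problem with two tiles, which proves the main result.
Section~5 shows that the brick can be made connected.

\subsection{Notation}

A \textbf{tile} is a non-empty finite subset of $\Z^2$, and its elements are called cells.
We write $e_1=(1,\,0)$, $e_2=(0,\,1)$ and $v=(v_1,\,v_2)$, and $[a,\,b]$ denotes the set of integers from $a$ to $b$.
The sum $\{a+b \mid a\in A,\, b\in B\}$ is written $A\oplus B$ when all the sums $a+b$ are distinct.
A tile $P$ \textbf{tiles $\Z^2$ by $W$} if $W\oplus P=\Z^2$.
Several tiles \textbf{tile} a set if that set is a disjoint union of translates of them.

Two cells are \textbf{adjacent} if they differ by $\pm e_1$ or $\pm e_2$.
They are \textbf{corner-adjacent} if they are distinct and both coordinates differ by at most $1$.
A tile is \textbf{connected} (respectively \textbf{corner-connected}) if any two of its cells are joined by a chain of
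adjacent (respectively corner-adjacent) cells of the tile.
So a tile is corner-connected exactly when the union of its closed unit squares is a connected subset of the plane.

\section{Simulating disconnected tiles with corner-connected tiles}

Kim showed that $k$ arbitrary tiles in $\Z^n$ can be simulated by $k$ connected tiles when $n\geq 3$ \cite[Theorems~2.5 and~5.1]{Kim}.
The method is to replace each cell by a tile that behaves like a cube but touches many of its own translates.
In this section we build such a tile in the plane, using the fact that two corner-connected paths can cross without sharing a cell.

\subsection{Rigid tiles}

A tile $S$ is \textbf{rigid} with lattice $\Lambda$ if the sets by which it tiles $\Z^2$ are exactly the cosets of $\Lambda$.
The following criterion will be used here and in Section~4.

\begin{lemma}\label{lem:rigid}
Let $\Lambda$ be a lattice with basis $\mu_1,\,\mu_2$, and let $\Lambda\oplus S=\Z^2$.
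Suppose that $W-\mu_1\subset W$ and $W-\mu_2\subset W$ whenever $S$ tiles $\Z^2$ by $W$. Then $S$ is rigid with lattice $\Lambda$.
\end{lemma}

\begin{proof}
Let $S$ tile $\Z^2$ by $W$, let $x,\,x'\in W$, and put $z=-t(\mu_1+\mu_2)$ for a large integer $t$.
There is $\mu\in\Lambda$ with $z\in S+x+\mu$.
Both coordinates of $\mu$ in the basis $\mu_1,\,\mu_2$ are negative when $t$ is large, so $x+\mu\in W$.
In the same way $z\in S+x'+\mu'$ with $\mu'\in\Lambda$ and $x'+\mu'\in W$.
Since $z$ is covered only once, $x+\mu=x'+\mu'$.
Hence $W$ lies in one coset of $\Lambda$. It is the whole coset, because otherwise some cell would be uncovered.
\end{proof}

\subsection{Constructing the corner-connected tiles}

\begin{lemma}\label{lem:cross}
Given $l\geq1$, one can compute a corner-connected rigid tile $S$ and a basis $\mu_1,\,\mu_2$ of its lattice with the following property.
For all $a,\,b\in[-l,\,l]$, not both zero, some cell of $S$ is corner-adjacent to some cell of $S+a\mu_1+b\mu_2$.
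\end{lemma}

\begin{proof}
Put $N=8l$ and $w=l(N+2)+1$, and let $\Lambda$ be generated by $\lambda_1=(N,\,2)$ and $\lambda_2=(-2,\,N)$.
Writing $\bar t\in\{0,\,1\}$ for the parity of $t$, consider the two zigzags
\[
H=\{(t,\,\bar t)\mid t\in[-w,\,w]\},\qquad V=\{(1-\bar t,\,t)\mid t\in[-w,\,w]\}.
\]
Their union is corner-connected, and we claim that its cells are distinct modulo $\Lambda$.
All vectors in $\Lambda$ have even coordinates, while the coordinate sum is even on $H$ and odd on $V$.
So two congruent cells lie in the same zigzag, and they differ by a vector of length at most $2w$ parallel to an axis.
A non-zero vector of $\Lambda$ parallel to an axis has length at least $(N^2+4)/2>2w$, which proves the claim.

We enlarge $H\cup V$ to a corner-connected tile $S_0$ with $\Lambda\oplus S_0=\Z^2$.
As long as some class modulo $\Lambda$ is missing, one of the missing classes contains a cell adjacent to the current tile, and we add that cell.

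Let $\lambda=(\alpha,\,\beta)=a\lambda_1+b\lambda_2$ with $a,\,b\in[-l,\,l]$.
Then $\alpha$ and $\beta$ are even and less than $w$ in absolute value, so
\begin{equation}\label{eq:cross}
(\alpha,\,0)\in H,\qquad (\alpha+1,\,0)\in V+\lambda,\qquad (\alpha,\,1)\in V+\lambda .
\end{equation}
In particular, $S_0$ has a cell adjacent to a cell of $S_0+\lambda$.

Now replace each cell $u$ of $S_0$ by the block $5u+[0,\,4]^2$, and put $\mu_i=5\lambda_i$.
We obtain $S$ by adding the two bumps
\[
z_1=5(N+1,\,0)+(0,\,2),\qquad z_2=5(-2,\,1)+(2,\,0)
\]
and removing the two dents $z_1-\mu_1$ and $z_2-\mu_2$.
By \eqref{eq:cross}, the bumps are attached to the blocks of $(N,\,0)$ and $(-2,\,0)$, and they lie in blocks not belonging to $S_0$.
The first dent is the middle of the left side of the block of $(1,\,-2)\in V$.
The second is the middle of the bottom side of the block of $(0,\,1-N)\in V$.
We have $5\Lambda\oplus S=\Z^2$.
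No corner of a block was removed, so $S$ is corner-connected and touches the required translates.

The only cell of $S$ without a vertical neighbor in $S$ is $z_1$, and the only one without a horizontal neighbor is $z_2$.
Both vertical neighbors of the first dent are in $S$, so in any tiling this dent is covered by the cell $z_1$ of another copy.
Likewise, the second dent is covered by the cell $z_2$ of another copy.
A copy at $x$ therefore forces copies at $x-\mu_1$ and $x-\mu_2$, and Lemma~\ref{lem:rigid} applies.
\end{proof}

\begin{theorem}\label{thm:simulate}
From tiles $P_1,\,\dots,\,P_k$ one can compute corner-connected tiles $P_1',\,\dots,\,P_k'$
which tile $\Z^2$ if and only if $P_1,\,\dots,\,P_k$ do.
\end{theorem}

\begin{proof}
Choose $l\geq 1$ such that each $P_i$ fits in a translate of $[0,\,l]^2$, and take $S$ from Lemma~\ref{lem:cross}.
Put $\varphi(a,\,b)=a\mu_1+b\mu_2$ and $P_i'=\varphi(P_i)\oplus S$.
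Any two copies of $S$ in $P_i'$ touch, so $P_i'$ is corner-connected.

A tiling by the $P_i$ gives a tiling by the $P_i'$ on applying $\varphi$.
Conversely, a tiling by the $P_i'$ is also a tiling by $S$.
After a translation, the copies of $S$ lie at the points of $\varphi(\Z^2)$.
These points are then tiled by the sets $\varphi(P_i)$, so the $P_i$ tile $\Z^2$.
\end{proof}

\section{Difference problems and undecidability}

Our bricks will slide horizontally, and a collision between two bricks can only detect the difference of their positions.
In this section we define a problem with constraints of this kind and reduce the domino problem to it in two ways.

\subsection{The domino problem and the difference problem}

Following~\cite{GT1}, a \textbf{domino set} $\cR=(\cW,\,\cR_1,\,\cR_2)$ consists of a non-empty finite set $\cW$ and two subsets $\cR_1,\,\cR_2$ of $\cW^2$.
It is \textbf{solvable} if there is a function $x\colon\Z^2\to\cW$ with $(x(v),\,x(v+e_k))\in\cR_k$ for all $v\in\Z^2$ and $k=1,\,2$.
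Wang tiles are a special case, so by Berger's theorem~\cite{Ber} it is undecidable whether a domino set is solvable.
This is the only outside result needed for our undecidability theorems.

A \textbf{difference system} $\cD$ consists of
\begin{itemize}
\item an integer $r\geq1$;
\item a finite set $E\subset\Z^2\setminus\{0\}$, and a set $\Delta_e\subset[-r,\,r]$ for each $e\in E$;
\item a set $\Theta\subset[-r,\,r]\setminus\{0\}$ with $\Theta=-\Theta$.
\end{itemize}
A \textbf{solution} of $\cD$ is a function $s\colon\Z^2\to[0,\,r]$ such that no two values of $s$ differ by an element of $\Theta$, and
\begin{equation}\label{eq:local}
s(v+e)-s(v)\notin\Delta_e\qquad\text{for all } v\in\Z^2,\ e\in E.
\end{equation}
A \textbf{weak solution} is a function $s\colon\Z^2\to\Z$ satisfying \eqref{eq:local} and
\begin{equation}\label{eq:rows}
s(v')-s(v)\in[-r,\,r]\setminus\Theta\qquad\text{whenever } |v_2'-v_2|\leq1 .
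\end{equation}
We say that $\cD$ \textbf{encodes} $\cR$ if $\cD$ has a solution when $\cR$ is solvable, and has no weak solution when $\cR$ is not solvable.

\begin{theorem}\label{thm:difference}
From a domino set $\cR$ one can compute
\begin{enumerate}
\item[(a)] a difference system with $E=\{e_1,\,e_2\}$ that encodes $\cR$;
\item[(b)] a difference system with $r=4$ that encodes $\cR$.
\end{enumerate}
\end{theorem}

\subsection{Recovering letters from differences}

Fix $\cR$, and call the elements of $\Sigma=\cW\times\Z/3\Z$ \textbf{letters}.
Let $K=4^{|\Sigma|}$, and let $c$ be a bijection from $\Sigma$ to $\{4,\,4^2,\,\dots,\,K\}$.
By looking at the smallest term, we see that
\begin{equation}\label{eq:independent}
\sum_{a\in\Sigma}k_a\,c(a)=0 \ \text{ with all } k_a\in[-3,\,3]\quad\Longrightarrow\quad \text{all } k_a=0 .
\end{equation}

A \textbf{root} is an integer $c(b)-c(a)$ with $a\neq b$.
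It is less than $K$ in absolute value, and it determines the pair $(a,\,b)$ by \eqref{eq:independent}.
For $k=1,\,2$, this root is \textbf{$k$-admissible} if $a=(x,\,\tau)$ and $b=(x',\,\tau+k)$ with $(x,\,x')\in\cR_k$.
The second components show that a $1$-admissible root is neither $2$-admissible nor the negative of a $1$-admissible root.

\begin{lemma}\label{lem:clique}
Let $Y$ be a set of at least three integers, any two of which differ by a root.
Then there is a unique pair $(t,\,\varepsilon)\in\Z\times\{1,\,-1\}$ with $Y\subset t+\varepsilon\,c(\Sigma)$.
\end{lemma}

\begin{proof}
Fix $y_0\in Y$, and write $y-y_0=c(b_y)-c(a_y)$ for every other $y\in Y$.
For two such elements $y\neq y'$, the number $c(b_y)-c(a_y)-c(b_{y'})+c(a_{y'})$ is a root.
By \eqref{eq:independent}, two of its four terms cancel. Hence exactly one of $a_y=a_{y'}$ and $b_y=b_{y'}$ holds.

Suppose $a_y=a_{y'}$ for one pair. If $a_{y''}$ were different, we would get $b_y=b_{y''}=b_{y'}$, which is false.
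So either all the $a_y$ equal one letter $a$, or all the $b_y$ equal one letter $b$, and not both.
In the first case $Y\subset y_0-c(a)+c(\Sigma)$, and in the second $Y\subset y_0+c(b)-c(\Sigma)$.

Conversely, let $Y\subset t+\varepsilon\,c(\Sigma)$ and $y_0=t+\varepsilon\,c(a_0)$.
Then all the $a_y$ equal $a_0$ if $\varepsilon=1$, and all the $b_y$ equal $a_0$ if $\varepsilon=-1$.
So $Y$ determines $\varepsilon$, $a_0$ and $t$.
\end{proof}

A \textbf{window} is a translate of $[0,\,2]\times[0,\,1]$.

\begin{lemma}\label{lem:height}
The domino set $\cR$ is solvable if and only if there is a function $h\colon\Z^2\to\Z$ such that
\begin{enumerate}
\item[(i)] $h(v+e_k)-h(v)$ is a $k$-admissible root for all $v\in\Z^2$ and $k=1,\,2$;
\item[(ii)] any two values of $h$ on a window are equal or differ by a root.
\end{enumerate}
If $\cR$ is solvable, then $h$ can be chosen with values in $c(\Sigma)$.
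\end{lemma}

\begin{proof}
If $x$ solves $\cR$, take $h(v)=c(x(v),\,v_1+2v_2)$.

Conversely, let $h$ satisfy (i) and (ii).
By (i), it takes three distinct values on each of the sets $\{v,\,v+e_1,\,v+2e_1\}$ and $\{v,\,v+e_1,\,v+e_2\}$.
Lemma~\ref{lem:clique} therefore assigns a pair $(t,\,\varepsilon)$ to each window.
Two windows that differ by $e_1$ or $e_2$ share one of these three-cell sets, so they have the same pair by uniqueness.
Hence $h(v)=t+\varepsilon\,c(a(v))$ for a single pair $(t,\,\varepsilon)$ and some $a\colon\Z^2\to\Sigma$.

Let $x(v)$ be the first component of $a(v)$.
If $\varepsilon=1$, then (i) says that $x$ solves $\cR$.
If $\varepsilon=-1$, it says that $(x(v+e_k),\,x(v))\in\cR_k$, so $v\mapsto x(-v)$ solves $\cR$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:difference}(a)]
Take $r=K$.
Let $\Delta_{e_k}$ consist of the elements of $[-K,\,K]$ that are not $k$-admissible roots,
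and let $\Theta$ consist of the non-zero elements of $[-K,\,K]$ that are not roots.
A function $h$ as in Lemma~\ref{lem:height} with values in $c(\Sigma)$ is a solution, and every weak solution satisfies (i) and (ii).
\end{proof}

\subsection{Using only five values}

For part (b), each row of $s$ will be a sawtooth that climbs from $0$ to $4$ and then drops.
The positions of the drops will record the function $h$.

Call a vector $(x,\,j)$ \textbf{short} if $|x|\leq 90K$ and either $j=1$, or $j=0$ and $x>0$.
A short vector is \textbf{allowed} if $x=30Ki+\rho$ with $i\in\Z$, where
\begin{itemize}
\item $\rho$ is a $1$-admissible root if $(i,\,j)=(1,\,0)$;
\item $\rho$ is a $2$-admissible root if $(i,\,j)=(0,\,1)$;
\item $\rho$ is a root or zero in all other cases, and $(i,\,j)\neq(0,\,0)$.
\end{itemize}
Let $\Psi$ be the set of short vectors that are not allowed.
Let $\cD$ be the system with $r=4$ and $\Theta=\varnothing$ in which \eqref{eq:local} consists of the conditions
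\begin{align}
s(v+e_1)-s(v)&\notin\{-3,\,-2,\,-1,\,2,\,3,\,4\},\label{eq:step}\\
s(v+11Ke_1)-s(v)&\neq0,\label{eq:move}\\
s(v+f+e_1)-s(v)&\neq-4\qquad(f\in\Psi).\label{eq:drops}
\end{align}

\begin{lemma}\label{lem:saw1}
If $\cR$ is solvable, then $\cD$ has a solution.
\end{lemma}

\begin{proof}
Take $h$ with values in $c(\Sigma)$ from Lemma~\ref{lem:height}, and put
\[
A=\{(30Ki+h(i,\,j),\ j)\mid (i,\,j)\in\Z^2\}.
\]
Every short difference of two points of $A$ is allowed. Consecutive points of $A$ in a row are between $29K$ and $31K$ apart.

Let $s=4$ on $A$ and $s=0$ on $A+e_1$.
Split each remaining horizontal interval into three intervals with lengths in $[9K,\,11K]$, and give these the values $1$, $2$, $3$ from left to right.
Then \eqref{eq:step} holds.
Two cells of a row with the same value are either less than $11K$ apart or more than $18K$ apart, so \eqref{eq:move} holds.
A violation of \eqref{eq:drops} would mean that $v\in A$ and $v+f\in A$, which is impossible for $f\in\Psi$.
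\end{proof}

\begin{lemma}\label{lem:saw2}
If $\cD$ has a weak solution, then $\cR$ is solvable.
\end{lemma}

\begin{proof}
Let $s$ be a weak solution. By \eqref{eq:rows} and \eqref{eq:step}, each step $s(v+e_1)-s(v)$ is $0$, $1$ or $-4$.
Call $v$ a \textbf{drop} if this step is $-4$.
A row takes at most five values, and by \eqref{eq:move} it is not constant on $11K+1$ consecutive cells.
So each row has infinitely many drops in both directions, and consecutive drops are at most $55K$ apart.

Let $u$ and $u'$ be drops in the same row or in neighboring rows.
By \eqref{eq:rows}, both $s(u)$ and $s(u')$ equal the maximum of $s$ on these rows.
Thus $s(u'+e_1)-s(u)=-4$, and \eqref{eq:drops} gives $u'-u\notin\Psi$.
In other words, every short difference of two drops is allowed.

Since $55K<59K$, consecutive drops in a row differ by $30K$ plus a $1$-admissible root.
For a drop in row $j$, some drop in row $j+1$ is at horizontal distance less than $16K$.
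Their horizontal difference must then be a $2$-admissible root.
The next drops to the right in these two rows differ horizontally by less than $3K$, so they also differ by a $2$-admissible root.
The same holds to the left.
We can therefore list the drops of each row $j$ from left to right as $(30Ki+h(i,\,j),\ j)$, $i\in\Z$,
in such a way that $h$ satisfies condition (i) of Lemma~\ref{lem:height}.

Two values of $h$ on a window differ by less than $3K$.
The difference of the corresponding drops, taken in a suitable order, is short and hence allowed.
So the two values are equal or differ by a root. This is condition (ii), and $\cR$ is solvable.
\end{proof}

Lemmas~\ref{lem:saw1} and~\ref{lem:saw2} prove Theorem~\ref{thm:difference}(b).

\section{Encoding the difference problem with two tiles}

We now come to the main result.

\begin{theorem}\label{thm:fixed}
Let $F=\{0,\,1,\,63,\,64\}\times\{0\}$. It is undecidable whether $F$ and a given tile $B$ tile $\Z^2$.
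\end{theorem}

The construction works for any difference system $\cD$. Fix one, and put
\[
q=4r+2,\qquad p=6r+4,\qquad \ell=12r+6,\qquad L=14r+7 .
\]
Note that $L$ is odd, that $L=\ell+2r+1$, and that $L=63$ when $r=4$.

\subsection{The filler}

Let $D=\{0,\,e_1\}$ be the horizontal domino, and let $G=\{0,\,Le_1\}$. The \textbf{filler} is
\[
F=D\oplus G=\{0,\,1,\,L,\,L+1\}\times\{0\}.
\]
The brick will also be of the form $B=B_0\oplus G$, so we can cancel the common factor $G$.
Call $C\subset\Z^2$ a \textbf{half-set} if $C\oplus G=\Z^2$.
A \textbf{run} of $C$ is a maximal horizontal interval contained in $C$.

\begin{lemma}\label{lem:half}
The tiles $F$ and $B_0\oplus G$ tile $\Z^2$ if and only if $D$ and $B_0$ tile some half-set.
Every half-set $C$ has the following properties.
\begin{enumerate}
\item[(i)] $C$ is invariant under translation by $2Le_1$.
\item[(ii)] No two cells of $C$ in the same row differ by an odd multiple of $Le_1$.
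\item[(iii)] Every row contains a run of $C$ of odd length, and every run has length at most $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a tiling of $\Z^2$, replace each $F+u$ by $D+u$ and each $(B_0\oplus G)+u$ by $B_0+u$.
The new tiles are disjoint, and their union is a half-set. This operation can be reversed.

A half-set contains exactly one of $z$ and $z+Le_1$ for every $z$, which gives (i) and (ii).
It also shows that each row has exactly $L$ cells of $C$ in a period of length $2L$.
The lengths of the runs in one period thus add up to the odd number $L$, which gives (iii).
\end{proof}

Dominoes cannot fill a run of odd length, so every such run must meet a copy of $B_0$.

\subsection{The brick}

Choose an even integer $m\geq\max(6,\,|E|+1)$.
The large-scale shape of the brick is a square with two dents and two bumps:
\begin{align*}
M={}&\bigl([0,\,m-1]^2\setminus\{(0,2),\,(0,3),\,(2,0),\,(2,1)\}\bigr)\\
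&\cup\{(m,2),\,(m,3),\,(2,m),\,(2,m+1)\}.
\end{align*}

\begin{lemma}\label{lem:M}
The tile $M$ is rigid with lattice $m\Z^2$.
\end{lemma}

\begin{proof}
Clearly $m\Z^2\oplus M=\Z^2$. Consider a tiling that contains $M$ itself.

The left, right and upper neighbors of $(2,\,1)$ are in $M$.
The only cell of $M$ that has none of these three neighbors in $M$ is $(2,\,m+1)$.
So $(2,\,1)$ is covered by $M-me_2$.

The cells $(1,\,2)$, $(0,\,1)$ and $(0,\,4)$ are in $M$.
So $(0,\,2)$ is covered by a cell $z$ of another copy for which $z+e_1$, $z-e_2$ and $z+2e_2$ are outside that copy.
The cells of $M$ without a lower neighbor in $M$ are $(2,\,2)$, $(0,\,4)$, $(m,\,2)$ and those of row $0$.
Among these, only $(m,\,2)$ meets the other two conditions.
So $(0,\,2)$ is covered by $M-me_1$, and Lemma~\ref{lem:rigid} applies.
\end{proof}

We divide each row of $\Z^2$ into intervals of length $2L$, called \textbf{sites}.
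For $x\in[0,\,2L-1]$, \textbf{position $x$ of site $(i,\,j)$} is the cell
\[
(2Li+x-\beta_j,\ j),\qquad\text{where }
\beta_j=\begin{cases}0&(j\text{ even}),\\ 2r+1&(j\text{ odd}).\end{cases}
\]
The shift of the odd rows will only be needed in Section~5.
A \textbf{tooth at $x$} is the domino formed by positions $x$ and $x+1$ of a site.
The \textbf{core} of a site is formed by the positions in $[p,\,\ell]$. Its length $6r+3$ is odd.

To each $e\in E$ we assign a different \textbf{test site} $z_e\in M$.
We take $z_{e_1}=(0,\,4)$ and $z_{e_2}=(2,\,2)$ if these vectors are in $E$, and choose the others in $[1,\,m-1]\times\{4\}$.
The tile $B_0$ is the union of the following pieces.
\begin{enumerate}
\item[(B1)] Each site $(i,\,j)\in M$ contains its core and a tooth at $0$, called the \textbf{guard}.
If $j$ is odd, it also contains teeth at $2,\,4,\,\dots,\,p-2$.
\item[(B2)] For each $e\in E$, site $z_e$ contains a tooth at $q-2\delta$ for every $\delta\in\Delta_e$,
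and site $z_e+me$ contains a tooth at $q$.
\item[(B3)] Site $(3,\,0)$ contains a tooth at $q+2\delta$ for every $\delta\in\Theta$,
and each of the sites $(3,\,0)$ and $(2,\,m)$ contains a tooth at $L+q$.
\end{enumerate}
The teeth in (B2) will enforce \eqref{eq:local} by direct collisions.
Those in (B3) will exclude the differences in $\Theta$ through Lemma~\ref{lem:half}(ii).

The pieces are disjoint.
Indeed, the teeth at $q\pm2\delta$ lie in even rows and within $[2r+2,\,6r+3]$, between the guard and the core.
The sites $z_e+me$ are distinct and lie outside $M$.

All pieces use positions in $[0,\,\ell]$, except for the teeth at $L+q$ in rows $0$ and $m$.
Positions $q$ and $q+1$ are not used in these two rows, because $0\notin\Theta$ and the teeth in (B2) lie in rows congruent to $2$ or $4$ modulo $m$.
Hence $B_0$ and $B_0+Le_1$ are disjoint, and we define the \textbf{brick} as
\[
B=B_0\oplus G .
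\]

\begin{lemma}\label{lem:complete}
If $\cD$ has a solution, then $F$ and $B$ tile $\Z^2$.
\end{lemma}

\begin{proof}
Let $s$ be a solution, and put
\[
Y=\bigcup_{v\in\Z^2}\{q+2s(v),\ q+2s(v)+1\}\subset[4r+2,\,6r+3].
\]
Let $C$ consist of the following positions of each site $(i,\,j)$:
\[
[0,\,L-1]\ \text{ if } m\nmid j,\qquad\qquad
\bigl([0,\,L-1]\setminus Y\bigr)\cup(Y+L)\ \text{ if } m\mid j .
\]
This is a half-set. For each $v\in\Z^2$, place a copy of $B_0$ at
\[
(2Lmv_1+2s(v),\ mv_2).
\]
Since $m$ is even, a piece at position $x$ of site $z$ is moved to position $x+2s(v)$ of site $z+mv$.

Every site can be written uniquely as $z+mv$ with $z\in M$. Fix one, and put $\sigma=s(v)$.
This site contains the pieces of copy $v$ coming from $z$.
Its core occupies $[p+2\sigma,\,\ell+2\sigma]\subset[p,\,L-1]$, and its guard lies in $[0,\,2r+1]$.
The site contains a piece of another copy only if $z=z_e$ for some $e$.
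That piece is a single tooth of copy $v-e$, at $q+2s(v-e)$.
It lies in $[4r+2,\,6r+3]$, so it misses the guard and the core.
It also misses the teeth at $q-2\delta+2\sigma$ with $\delta\in\Delta_e$, by \eqref{eq:local}.
So the copies are disjoint.

They are also contained in $C$. This needs checking only in rows divisible by $m$.
There the guards and cores miss $Y$, and the teeth at $L+q+2\sigma$ lie in $Y+L$.
The teeth at $q+2\delta+2\sigma$ with $\delta\in\Theta$ miss $Y$, since $\sigma+\delta$ is not a value of $s$.

It remains to fill the rest of $C$ in each site.
To the left of the core, the uncovered part is a union of pairs $\{2t,\,2t+1\}$.
Between the core and position $L$ there are $2r-2\sigma$ consecutive uncovered positions.
The uncovered part of $Y+L$, if present, is again a union of disjoint pairs of consecutive positions.
So $D$ and $B_0$ tile $C$, and Lemma~\ref{lem:half} applies.
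\end{proof}

For the converse, we first show that the bricks in any tiling are arranged in a grid.

\begin{lemma}\label{lem:grid}
Suppose that $D$ and $B_0$ tile a half-set $C$.
After a vertical translation, the copies of $B_0$ lie at the points
\[
(2Lmv_1+d(v),\ mv_2),\qquad v\in\Z^2,
\]
for a function $d\colon\Z^2\to\Z$ such that $|d(v')-d(v)|\leq2r$ whenever $|v_2'-v_2|\leq1$.
\end{lemma}

\begin{proof}
The tiling splits $C$ into cores and horizontal dominoes.
Each core comes with a guard, and we call the first coordinate of the left cell of that guard the \textbf{origin} of the core.
A core with origin $x$ and its guard occupy $x+\Pi$ in their row, where $\Pi=\{0,\,1\}\cup[p,\,\ell]$.
Since $\ell=2p-2$, differences within the core give $[0,\,p-2]$, and differences between the core and the guard give $[p-1,\,\ell]$.
Thus $\Pi-\Pi=[-\ell,\,\ell]$.
If two cores in the same row have origins $x$ and $x'$, Lemma~\ref{lem:half}(ii) shows that $x-x'+[-\ell,\,\ell]$ contains no odd multiple of $L$.
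As $L-\ell=2r+1$, we obtain:
\begin{equation}\label{eq:near}
x-x'\ \text{ is within } 2r \text{ of a multiple of } 2L .
\end{equation}

Fix a row $y$ and a run $J$ of odd length in it. The run $J$ contains a core; let $b_y$ be its origin.
For each $i\in\Z$, the odd run $J+2Lie_1$ also contains a core.
Its origin is at distance less than $L$ from $b_y+2Li$, and hence within $2r$ by \eqref{eq:near}.
Two cores whose origins are within $4r$ of each other would overlap.
So row $y$ has exactly one core with origin within $2r$ of $b_y+2Li$, and we give it the \textbf{address} $(i,\,y)$.
By \eqref{eq:near}, every core receives an address.
We change the numbers $b_y$ by multiples of $2L$, relabeling the addresses accordingly, so that $|b_{y+1}-b_y|\leq L$ for all $y$.

Consider a copy $B_0+(x_0,\,y_0)$.
Its core coming from site $(i,\,j)\in M$ has address $(i+k_j,\ y_0+j)$, where $k_j$ is determined by
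\begin{equation}\label{eq:address}
|x_0-\beta_j-b_{y_0+j}-2Lk_j|\leq2r .
\end{equation}
This defines $k_j$ for every $j\in[0,\,m+1]$. Comparing consecutive values of $j$ gives
\[
2L\,|k_{j+1}-k_j|\leq 4r+(2r+1)+L<2L .
\]
So all the $k_j$ equal one integer $k$, and the addresses of the cores of this copy form $M+(k,\,y_0)$.

Each address belongs to exactly one core, so these translates of $M$ tile $\Z^2$.
By Lemma~\ref{lem:M}, the points $(k,\,y_0)$ form a coset of $m\Z^2$.
After translating vertically and adding one multiple of $2L$ to all the $b_y$, we may assume that this coset is $m\Z^2$.
For the copy with $(k,\,y_0)=mv$, put $d(v)=x_0-2Lmv_1$.

Let $v_2'\in\{v_2,\,v_2-1\}$. Both copies $v$ and $v'$ have cores in row $y=mv_2$, and $\beta_0=\beta_m=0$.
By \eqref{eq:address}, both $d(v)$ and $d(v')$ are within $2r$ of $b_y$.
So $|d(v')-d(v)|\leq4r$, and \eqref{eq:near} improves this to $2r$.
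\end{proof}

\begin{lemma}\label{lem:sound}
If $F$ and $B$ tile $\Z^2$, then $\cD$ has a weak solution.
\end{lemma}

\begin{proof}
Take $C$ and $d$ from Lemmas~\ref{lem:half} and~\ref{lem:grid}, and put $s(v)=\lfloor d(v)/2\rfloor$.
Then $|s(v')-s(v)|\leq r$ whenever $|v_2'-v_2|\leq1$. Moreover, for all $v$ and $v'$,
\begin{equation}\label{eq:floor}
s(v')-s(v)=\delta\quad\Longrightarrow\quad|d(v')-d(v)-2\delta|\leq1 .
\end{equation}

Suppose that $s(v+e)-s(v)=\delta\in\Delta_e$.
Consider the tooth at $q-2\delta$ in site $z_e$ of copy $v+e$, and the tooth at $q$ in site $z_e+me$ of copy $v$.
They lie in the same row, and their left cells differ by $d(v+e)-d(v)-2\delta$.
By \eqref{eq:floor} they overlap, which is impossible. So \eqref{eq:local} holds.

Suppose next that $v_2'\in\{v_2,\,v_2-1\}$ and $s(v')-s(v)=\delta\in\Theta$.
By (B3), both copies $v$ and $v'$ have a tooth in row $mv_2$, with left cells at first coordinates congruent to
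\[
d(v)+q+2\delta\qquad\text{and}\qquad d(v')+q+L\pmod{2L}
\]
respectively. By \eqref{eq:floor}, a cell of one tooth and a cell of the other differ by an odd multiple of $Le_1$.
This contradicts Lemma~\ref{lem:half}(ii). Since $\Theta=-\Theta$, condition \eqref{eq:rows} holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Given a domino set $\cR$, compute a system with $r=4$ that encodes it by Theorem~\ref{thm:difference}(b), and construct its brick $B$.
The filler is $\{0,\,1,\,63,\,64\}\times\{0\}$.
By Lemmas~\ref{lem:complete} and~\ref{lem:sound}, the two tiles tile $\Z^2$ if and only if $\cR$ is solvable.
\end{proof}

Applying Theorem~\ref{thm:simulate} to the filler and the brick gives the following.

\begin{corollary}\label{cor:corner}
It is undecidable whether two given corner-connected tiles tile $\Z^2$.
\end{corollary}

\section{Making the brick connected}

The brick in Theorem~\ref{thm:fixed} is disconnected, since its teeth in (B2) reach distant bricks.
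If we let $L$ grow instead, only neighboring bricks need to touch.

\begin{theorem}\label{thm:connected}
Given a connected tile $B$ and an odd integer $L\geq 3$, it is undecidable whether $B$ and $\{0,\,1,\,L,\,L+1\}\times\{0\}$ tile $\Z^2$.
\end{theorem}

By Theorem~\ref{thm:difference}(a) and Lemmas~\ref{lem:complete} and~\ref{lem:sound}, it is enough to prove the next lemma.

\begin{lemma}
If $E=\{e_1,\,e_2\}$, then the brick $B$ is connected.
\end{lemma}

\begin{proof}
Each piece of $B_0$ appears twice in $B$, at distance $L$.
For a site $(i,\,j)$, we measure first coordinates from $2Li$.
If $(i,\,j)\in M$ and $j$ is odd, the site contributes the two bars
\[
I_1=[-2r-1,\ \ell-2r-1],\qquad I_2=I_1+L=[\ell,\ 2\ell].
\]
If $(i,\,j)\in M$ and $j$ is even, it contributes the two bars $[p,\,\ell]$ and $[L+p,\,L+\ell]$, together with some teeth.
From the values of $p$, $\ell$ and $L$ we have
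\begin{equation}\label{eq:contain}
\begin{gathered}
[0,\,p]\subset I_1,\qquad \{\ell\}\cup[L,\,L+p]\subset I_2,\\
\{L+\ell\}\cup[2L,\,2L+p]\subset I_1+2L .
\end{gathered}
\end{equation}

We first show that the union of all the bars is connected.
If two sites of $M$ are vertical neighbors, their four bars form a connected set, with contacts at $p$, $\ell$ and $L+p$.
Every maximal vertical segment of $M$ has at least two sites, so the bars of each segment form a connected set.
Next, if $j$ is even and both $(i,\,j)$ and $(i+1,\,j+1)$ are in $M$, their bars are in contact at $L+\ell$.
Taking $(i,\,j)=(0,\,0)$ and $(0,\,4)$ joins both segments of column $0$ to column $1$.
Taking $(i,\,j)=(i,\,2)$ for $1\leq i\leq m-1$ joins the columns $1,\,\dots,\,m$, each of which is a single segment.

Now consider a tooth within positions $[0,\,p-1]$ of a site $(i,\,j)$ with $j$ even.
By \eqref{eq:contain}, both of its copies are adjacent to bars provided that $(i,\,j-1)$ or $(i,\,j+1)$ is in $M$.
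This is true for every site of $M$.
It is also true for the sites $z_{e_1}+me_1=(m,\,4)$ and $z_{e_2}+me_2=(2,\,m+2)$, which lie directly above the bumps of $M$.

The remaining teeth are those at $L+q$, whose copies start at $L+q$ and $2L+q$.
For site $(3,\,0)$, they are adjacent to bars of $(3,\,1)$ and $(4,\,1)$.
For site $(2,\,m)$, they are adjacent to bars of $(2,\,m-1)$ and $(3,\,m-1)$.
Hence $B$ is connected.
\end{proof}

\section{Conclusion}

We have shown that translational tiling of $\Z^2$ with two tiles is undecidable.
Together with the results for $n=1$, for $(2,\,1)$~\cite{Bha} and for $(3,\,1)$~\cite{DL}, this completes the classification:
tiling $\Z^n$ by translates of at most $k$ finite sets is decidable if and only if $n=1$ or $(n,\,k)=(2,\,1)$.
By Corollary~\ref{cor:corner}, the answer is the same for tiles that are connected as closed subsets of $\mathbb{R}^n$.

Theorem~\ref{thm:fixed} also gives an aperiodic pair:
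some tile $B$ tiles $\Z^2$ together with $\{0,\,1,\,63,\,64\}\times\{0\}$, but no such tiling has a non-zero period.
This is Wang's classical argument.
A planar tiling with one period can be turned into one with two independent periods by the pigeonhole principle.
If no such $B$ existed, we could decide the problem by searching simultaneously for a doubly periodic tiling
and for a finite square that cannot be covered.

When every tile must be connected through edges, the pairs $(2,\,2)$ and $(2,\,3)$ remain open.
Theorem~\ref{thm:connected} misses this requirement only because the filler has two components instead of one.
No substitution of the kind used in Section~2 can join them.
Indeed, suppose that $\Lambda\oplus S=\Z^2$ for a lattice $\Lambda$, let $\mu\in\Lambda$ be non-zero and $L\geq5$ be odd,
and put $F'=\{0,\,\mu,\,L\mu,\,(L+1)\mu\}\oplus S$.
Then $F'$ meets $F'+(L-1)\mu$ but not $F'+2\mu$.
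By the universal chord theorem~\cite{Hop}, a compact connected subset of the plane that meets its translate by a positive integer multiple of a vector
also meets its translate by that vector.
Applied to the union of the unit segments joining adjacent cells of $F'$, this shows that $F'$ is not connected.
The case of two connected tiles will therefore need a different filler, if it is undecidable at all.

\end{document}
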